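\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=2.1cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\fm}{\mathfrak m}

\begin{document}

\title[Solvability of Brezis--Nirenberg problems in convex domains]{The exact solvability range of three-dimensional Brezis--Nirenberg problems in symmetric convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brezis and Nirenberg proved that the Dirichlet problem for $-\Delta u=\lambda u+u^5$ in a ball of $\R^3$ has a positive solution exactly when $\lambda_1/4<\lambda<\lambda_1$. We determine the solvability range for every centrally symmetric bounded convex domain, and for all convex domains close to one. It is $(\lambda^*,\lambda_1)$, where $\lambda^*$ is the first value at which the Robin function of $-\Delta-\lambda$ vanishes. No assumption is made on the energy or the Morse index of the solutions. The result also holds for the critical Hartree nonlinearity and, in symmetric domains, for symmetric convex potentials. In an arbitrary convex domain there is no positive solution for $\lambda\le\lambda^*/5$, while in symmetric star-shaped domains there can be solutions with $\lambda/\lambda^*$ arbitrarily small. The proof writes the Pohozaev identity as a double integral and shows that its kernel is positive up to $\lambda^*$.
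\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background}
Let $\Omega\subset\R^3$ be a bounded domain with first Dirichlet eigenvalue $\lambda_1$. For which $\lambda$ does the problem
\begin{equation}\label{BN}
-\Delta u=\lambda u+u^5,\quad u>0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega
\end{equation}
have a solution? For a ball, Brezis and Nirenberg \cite{BN} found the answer $\lambda_1/4<\lambda<\lambda_1$. Their nonexistence proof uses the radial symmetry of solutions to pass to an ordinary differential equation. In strictly star-shaped domains they excluded small positive $\lambda$, without a sharp bound.

For minimizers of the associated Sobolev quotient the picture is complete. Druet \cite{D} confirmed a conjecture of Brezis \cite{B} by showing that a minimizer exists exactly when the Robin function of the linear part is negative somewhere. For \eqref{BN} this means $\lambda^*<\lambda<\lambda_1$, with $\lambda^*$ as in \eqref{lstar} below. Frank, K\"onig and Kova\v r\'{\i}k \cite{FKK} described how minimizers concentrate at the threshold. De Nitti and K\"onig \cite{DK} carried this theory over to the fractional Laplacian. Vaira, Wu and Yang \cite{VWY}, whose paper is our starting point, extended it to fractional Hartree equations, and they give references for the Hartree problem with the ordinary Laplacian.

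These criteria say nothing about solutions that are not minimizers. Such solutions can exist below $\lambda^*$: in domains with nontrivial topology they exist for $\lambda=0$ \cite{BC}. Blow-up analysis \cite{DL,KL} describes the unbounded sequences of solutions, but does not exclude bounded ones. Whether the variational threshold is also the threshold of solvability is a question that goes back to \cite{BN,B}. Budd and Humphries \cite{BH} discuss a conjecture of McLeod to this effect and test it numerically in boxes and cylinders. To our knowledge, the ball has remained the only bounded convex domain for which the solvability range of \eqref{BN} is known.

We show that the Robin function decides the solvability of the equation in all symmetric convex domains, for both the Sobolev and the Hartree nonlinearity.

\subsection{Setting}
Let $a\in C(\overline\Omega)$ be such that $L:=-\Delta+a$ is coercive on $H^1_0(\Omega)$. We consider
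\begin{equation}\label{P}
-\Delta u+au=f(u),\quad u>0\quad\text{in }\Omega,\qquad u\in H^1_0(\Omega),
\end{equation}
where $u$ is extended by zero and
\begin{equation}\label{f}
f(u)=u^5\qquad\text{or}\qquad f(u)=\bigl(|x|^{-\mu}*u^{6-\mu}\bigr)u^{5-\mu},\quad 0<\mu<3 .
\end{equation}
The corresponding norms are
\[
\cN(u)=\|u\|_6\qquad\text{or}\qquad
\cN(u)=\left(\iint\frac{|u(x)|^{6-\mu}|u(y)|^{6-\mu}}{|x-y|^\mu}\,dx\,dy\right)^{\frac1{12-2\mu}},
\]
and we put
\[
\cS(a):=\inf_{u\in H^1_0(\Omega)\setminus\{0\}}\frac{\int_\Omega(|\nabla u|^2+au^2)}{\cN(u)^2},\qquad
\cS:=\inf_{u\in \dot H^1(\R^3)\setminus\{0\}}\frac{\int_{\R^3}|\nabla u|^2}{\cN(u)^2}.
\]
By the sharp Sobolev and Hardy--Littlewood--Sobolev inequalities \cite{L}, in both cases $\cS$ is attained by the bubbles $U_{z,\delta}(x)=\delta^{1/2}(\delta^2+|x-z|^2)^{-1/2}$.

Let $G_a$ be the Dirichlet Green function of $L$, normalized by $LG_a(\cdot,y)=4\pi\delta_y$. Its regular part and the Robin function are
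\[
H_a(x,y):=\frac1{|x-y|}-G_a(x,y),\qquad \phi_a(x):=H_a(x,x).
\]
For constant potentials we define
\begin{equation}\label{lstar}
\lambda^*=\lambda^*(\Omega):=\sup\{\lambda<\lambda_1:\ \phi_{-\lambda}\ge0\text{ in }\Omega\}.
\end{equation}
One has $0<\lambda^*<\lambda_1$, and $\phi_{-\lambda}\geq0$ in $\Omega$ exactly when $\lambda\le\lambda^*$. The number $\lambda^*$ does not increase when $\Omega$ is enlarged.

We call the pair $(\Omega,a)$ \emph{centered} if it is invariant under a subgroup of $O(3)$ whose only fixed vector is $0$. For constant $a$ we simply say that $\Omega$ is centered. The main example is $\Omega=-\Omega$ with $a$ even. The regular tetrahedron is another.

\subsection{Main results}
Except in Theorem~\ref{thm:star}, $f$ is either of the nonlinearities in \eqref{f}, and no smoothness of $\partial\Omega$ is required.

\begin{thm}[Characterization of solvability]\label{thm:main}
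Let $\Omega\subset\R^3$ be a bounded convex domain, and let $a\in C(\overline\Omega)$ be a convex function such that $-\Delta+a$ is coercive. If $(\Omega,a)$ is centered, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\phi_a(0)<0$.
\item $\cS(a)<\cS$.
\item $\cS(a)$ is attained.
\item Problem \eqref{P} has a solution.
\end{enumerate}
\end{thm}

\begin{cor}[The solvability range]\label{cor:range}
Let $\Omega\subset\R^3$ be bounded, convex and centered. Then \eqref{P} with $a\equiv-\lambda$ has a solution if and only if $\lambda^*<\lambda<\lambda_1$. For a box with sides $l_1,l_2,l_3$, the number $\lambda^*$ is the unique root in $(0,\lambda_1)$ of
\begin{equation}\label{box}
\int_0^\infty\Bigl(1-e^{\lambda t}\prod_{i=1}^3\sum_{n\in\mathbb Z}(-1)^ne^{-n^2l_i^2/4t}\Bigr)\frac{dt}{t^{3/2}}=0 .
\end{equation}
\end{cor}

To treat convex domains without symmetry, recall that the Minkowski asymmetry $\fm$ of $\Omega$ is the least number such that $-(\Omega-z)\subset\fm(\Omega-z)$ for some $z\in\Omega$. It satisfies $1\le\fm\le3$, with $\fm=1$ exactly for centrally symmetric domains \cite{G}.

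\begin{thm}[Convex domains without symmetry]\label{thm:convex}
Let $a\equiv-\lambda$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item In every bounded convex domain of $\R^3$, problem \eqref{P} has no solution for $\lambda\le\lambda^*/(2\fm-1)$. In particular it has none for $\lambda\le\lambda^*/5$.
\item Let $\Omega_0$ be bounded, convex and centered. If a convex domain $\Omega$ is close enough to $\Omega_0$ in the Hausdorff distance, then \eqref{P} has a solution in $\Omega$ if and only if $\lambda^*(\Omega)<\lambda<\lambda_1(\Omega)$.
\end{enumerate}
\end{thm}

Convexity cannot be weakened to star-shapedness, even at the price of a constant factor.

\begin{thm}[Star-shaped domains]\label{thm:star}
For every $\lambda\in(0,\pi^2/4)$ there is a smooth, centrally symmetric, strictly star-shaped domain $\Omega\subset\R^3$ such that $\lambda^*(\Omega)\ge\pi^2/4$ and \eqref{BN} has a solution.
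\end{thm}

The nonexistence statements rest on a linear result, which needs no symmetry.

\begin{thm}[Comparison with the Newton kernel]\label{thm:green}
Let $\Omega\subset\R^3$ be a bounded convex domain, and let $a\in C(\overline\Omega)$ be a convex function such that $-\Delta+a$ is coercive. Then $\phi_a\ge0$ in $\Omega$ if and only if
\begin{equation}\label{newton}
G_a(x,y)\le\frac1{|x-y|}\qquad\text{for all }x,y\in\Omega .
\end{equation}
\end{thm}

\subsection{Comments on the results}
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The equivalence of (i)--(iii) in Theorem~\ref{thm:main} is Druet's criterion or its Hartree analogue. What is new is that (iv) implies the other three.

\item By the Pohozaev identity, a solution of \eqref{P} satisfies $\iint Z(x,y)f(u)(x)f(u)(y)\,dx\,dy=0$, where
\[
Z=-(1+x\cdot\nabla_x+y\cdot\nabla_y)G_a .
\]
Since $f(u)>0$, it is enough to prove that $Z>0$ off the diagonal. We deduce this from \eqref{newton} through an inequality for the heat kernel. The same inequality makes \eqref{newton} strict, so \eqref{newton} persists as the potential is lowered, until the Robin function vanishes.

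\item Several ingredients come from earlier work. The log-concavity of heat kernels and the variance inequality behind Lemma~\ref{lem:contraction} are due to Brascamp and Lieb \cite{BL}. Concavity properties of Green kernels in convex domains were studied by Borell \cite{Bo2} and recently by Liang and Wang \cite{LW}. For $a=0$, Grossi and Takahashi \cite{GT} used the sign of a dilation derivative of $G_0$ to exclude multiple blow-up in convex domains. Benguria, Frank and Loss \cite{BFL} derived a sharp Sobolev inequality from a bound of the form \eqref{newton}. The main new step is Proposition~\ref{prop:tail}.

\item We do not prove that $(\lambda^*,\lambda_1)$ is the exact range in every convex domain. Nor do we treat the fractional operators of \cite{DK,VWY}, whose heat kernels lack the log-concavity used here.
\end{enumerate}

\subsection{Organization of the paper}
Section~\ref{sec:upper} gives existence when the Robin function is negative somewhere, which bounds the threshold of solvability from above. The matching lower bound takes two steps. Section~\ref{sec:heat} contains the heat kernel estimates. Section~\ref{sec:kernel} applies them to the Pohozaev kernel and proves Theorem~\ref{thm:green}. Theorem~\ref{thm:main} and Corollary~\ref{cor:range} follow in Section~\ref{sec:main}, and Theorems~\ref{thm:convex} and \ref{thm:star} in Section~\ref{sec:rest}. Standard facts on Green functions are gathered in the Appendix.

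\subsection{Notation}
Except in Section~\ref{sec:star}, $\Omega$ and $a$ are as in Theorem~\ref{thm:green}. We write $r=|x-y|$ and $D=\operatorname{diam}\Omega$. The kernel of $e^{-tL}$ with Dirichlet conditions is $p_t(x,y)$, and
\[
g_t(w):=(4\pi t)^{-3/2}e^{-|w|^2/4t},\qquad q_t(x,y):=\frac{p_t(x,y)}{g_t(x-y)} .
\]
Both $p_t$ and $q_t$ are symmetric and positive on $\Omega\times\Omega$, and are extended by zero. The Feynman--Kac formula reads
\begin{equation}\label{FK}
q_t(x,y)=\mathbb E\Bigl[e^{-t\int_0^1a(X_s)ds}\,\mathbf 1_{\{X_s\in\Omega\text{ for all }s\}}\Bigr],\qquad X_s=(1-s)x+sy+\sqrt{2t}\,b_s,
\end{equation}
where $b$ is a standard Brownian bridge on $[0,1]$. For $z\in\Omega$ we set
\[
\cD_z:=(x-z)\cdot\nabla_x+(y-z)\cdot\nabla_y,\qquad Z_z:=-(1+\cD_z)G_a .
\]

\section{Proof of the upper bound}\label{sec:upper}

The following result is well known \cite{B,BN,GY}. We include a short proof that covers both nonlinearities.

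\begin{Prop}\label{prop:exist}
If $\phi_a(z)<0$ for some $z\in\Omega$, then $\cS(a)<\cS$. If $\cS(a)<\cS$, then $\cS(a)$ is attained. If $\cS(a)$ is attained, then \eqref{P} has a solution.
\end{Prop}

\begin{proof}
Let $U=U_{z,\delta}$ and $A=\int_{\R^3}U^6$. Then $-\Delta U=3U^5$, $\int_{\R^3}U^5=\frac{4\pi}3\delta^{1/2}$ and $\cS=3A/\cN(U)^2$. Let $v\in H^1_0(\Omega)$ solve $Lv=3U^5$, and put $\vartheta=A^{-1}\int U^5v$. Since $H_a$ is continuous and $|H_a|\le C/r$,
\[
A\vartheta=\frac3{4\pi}\iint_{\Omega\times\Omega}U^5(x)G_a(x,y)U^5(y)\,dx\,dy=A-\frac{4\pi}{3}\phi_a(z)\delta+o(\delta).
\]
Hence $\vartheta>1$ for small $\delta$. As $U$ minimizes the quotient defining $\cS$, the derivative of $\cN$ at $U$ is a multiple of $U^5$. Convexity and homogeneity of $\cN$ then give $\cN(v)\ge\vartheta\cN(U)$. Since $\int(|\nabla v|^2+av^2)=3A\vartheta$, we get $\cS(a)\le\cS/\vartheta<\cS$.

Next let $u_n\rightharpoonup u$ be a minimizing sequence with $\cN(u_n)=1$. The Brezis--Lieb lemma, or its nonlocal version \cite{GY}, gives $\cN(u)^2+\cN(u_n-u)^2\ge1+o(1)$. Splitting the quadratic form gives
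\[
\cS(a)\ge\cS(a)\,\cN(u)^2+\cS\,\cN(u_n-u)^2+o(1).
\]
If $\cS(a)<\cS$, it follows that $\cN(u_n-u)\to0$, and $u$ is a minimizer.

Finally, if $u$ is a minimizer then so is $|u|$. A multiple of $|u|$ solves the equation, and it is positive by the strong maximum principle.
\end{proof}

\section{Proof of the lower bound I: heat kernel estimates}\label{sec:heat}

\subsection{Log-concavity and a contraction estimate}
We use two results that can be found in \cite{BL}. The first is Pr\'ekopa's theorem that marginals of log-concave functions are log-concave. The second concerns a probability measure $\nu$ on $\R^3$ whose density is $e^{-\alpha|w|^2/2}$ times a log-concave function. It states that $\operatorname{Var}_\nu F\le\alpha^{-1}\int|\nabla F|^2d\nu$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cov}
|\operatorname{Cov}_\nu(F_1,F_2)|\le\alpha^{-1}\operatorname{Lip}(F_1)\operatorname{Lip}(F_2).
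\end{equation}

\begin{lem}\label{lem:contraction}
For every $t>0$ the function $(x,y)\mapsto q_t(x,y)$ is log-concave, and
\begin{equation}\label{contraction}
\left|\nabla_z\log\frac{p_t(x,z)}{p_t(y,z)}\right|\le\frac{|x-y|}{2t}\qquad\text{for all }x,y,z\in\Omega .
\end{equation}
\end{lem}

\begin{proof}
Fix $h>0$. The function $\chi=e^{-ha}\mathbf 1_\Omega$ is log-concave. Define smooth positive kernels on $\R^3\times\R^3$ by
\[
k_1(x,z)=g_h(x-z),\qquad k_{n+1}(x,z)=\int k_n(x,w)\chi(w)g_h(w-z)\,dw .
\]
Then
\begin{equation}\label{discrete}
\frac{k_n(x,z)}{g_{nh}(x-z)}=\mathbb E\prod_{i=1}^{n-1}\chi\Bigl(\bigl(1-\tfrac in\bigr)x+\tfrac inz+\sqrt{2nh}\,b_{i/n}\Bigr),
\end{equation}
which is log-concave in $(x,z)$ by Pr\'ekopa's theorem.

We claim that for all unit vectors $e,e'$,
\begin{equation}\label{mixed}
\bigl|(e\cdot\nabla_x)(e'\cdot\nabla_z)\log k_n(x,z)\bigr|\le\frac1{2nh}.
\end{equation}
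This is clear for $n=1$. Assume it for $n$, and let $\nu$ be the probability measure proportional to $k_n(x,w)\chi(w)g_h(w-z)\,dw$. Differentiating under the integral sign,
\[
(e\cdot\nabla_x)(e'\cdot\nabla_z)\log k_{n+1}(x,z)=\operatorname{Cov}_\nu\Bigl(e\cdot\nabla_x\log k_n(x,w),\ \frac{e'\cdot w}{2h}\Bigr).
\]
By the log-concavity of \eqref{discrete}, inequality \eqref{cov} applies with $\alpha=\frac1{2nh}+\frac1{2h}$. The two Lipschitz constants are at most $\frac1{2nh}$ and $\frac1{2h}$. So the covariance is at most $\frac1{2(n+1)h}$ in absolute value, which proves the claim.

Integrating \eqref{mixed} along two segments, we obtain
\[
\left|\log\frac{k_n(x,z)\,k_n(y,z')}{k_n(y,z)\,k_n(x,z')}\right|\le\frac{|x-y|\,|z-z'|}{2nh}.
\]
Now take $h=t/n$ and let $n\to\infty$. Since $\Omega$ is convex, a bridge with endpoints in $\Omega$ that meets $\partial\Omega$ almost surely leaves $\overline\Omega$. Hence \eqref{FK}, \eqref{discrete} and dominated convergence give $k_n\to p_t$ pointwise on $\Omega\times\Omega$. Log-concavity and the last inequality pass to the limit, and letting $z'\to z$ yields \eqref{contraction}.
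\end{proof}

\subsection{The tail inequality}
For the Laplacian on $\R^3$ one has $q_t\equiv1$, and the two sides of the next inequality are equal.

\begin{Prop}[Tail inequality]\label{prop:tail}
Assume \eqref{newton}. Then for all $x,y\in\Omega$ and $T>0$,
\begin{equation}\label{tail}
\int_T^\infty q_t(x,y)\,\frac{dt}{t^{3/2}}<\frac{2\,q_T(x,y)}{\sqrt T}.
\end{equation}
\end{Prop}

\begin{proof}
Let $c=\frac{x+y}2$. For $s>0$ define
\begin{equation}\label{V}
V_s(z):=e^{r^2/16s}\sqrt{p_s(x,z)\,p_s(y,z)}=g_s(z-c)\sqrt{q_s(x,z)\,q_s(y,z)} .
\end{equation}
By the semigroup property,
\begin{equation}\label{normV}
\|V_{t/2}\|_2^2=e^{r^2/4t}p_t(x,y)=(4\pi t)^{-3/2}q_t(x,y).
\end{equation}

\emph{Step 1: $V$ is a subsolution.} The convex function $a$ is locally Lipschitz in $\Omega$, so $p_s(x,\cdot)$ and $p_s(y,\cdot)$ are classical solutions of $(\partial_s+L)v=0$. Their logarithms solve $\partial_s\ell=\Delta\ell+|\nabla\ell|^2-a$. Averaging these two equations and using \eqref{contraction}, we find
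\[
(\partial_s+L)V_s=\left(\frac14\Bigl|\nabla_z\log\frac{p_s(x,z)}{p_s(y,z)}\Bigr|^2-\frac{r^2}{16s^2}\right)V_s\le0 .
\]
Moreover $V_s$ vanishes continuously on $\partial\Omega$. Put $v=V_{T/2}$. The maximum principle gives $0\le V_{(T+t)/2}\le e^{-tL/2}v$, and therefore $\|V_{(T+t)/2}\|_2^2\le\langle v,e^{-tL}v\rangle$. We integrate over $t>0$ and use \eqref{normV} and \eqref{newton}:
\begin{equation}\label{step1}
\int_T^\infty(4\pi t)^{-3/2}q_t(x,y)\,dt\le\langle v,L^{-1}v\rangle\le\int_{|w|<D}\frac1{4\pi|w|}\int_{\R^3}v\bigl(z+\tfrac w2\bigr)v\bigl(z-\tfrac w2\bigr)\,dz\,dw .
\end{equation}

\emph{Step 2: the autocorrelation of $v$.} By \eqref{V} and Lemma~\ref{lem:contraction}, $v$ is the product of $g_{T/2}(\cdot-c)$ and a log-concave function. Hence
\[
v\bigl(z+\tfrac w2\bigr)v\bigl(z-\tfrac w2\bigr)\le e^{-|w|^2/4T}v(z)^2 .
\]
The right-hand side of \eqref{step1} is therefore at most
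\[
\|v\|_2^2\int_0^D\rho\,e^{-\rho^2/4T}d\rho<2T\|v\|_2^2=2T(4\pi T)^{-3/2}q_T(x,y).\qedhere
\]
\end{proof}

We shall apply \eqref{tail} in integrated form. Let $W\in C^1([0,\infty))$ satisfy $W(0)=0$, $W'\ge0$ and $W'\not\equiv0$, with $W'$ bounded and $W'(t)=O(t)$ at $0$. Multiplying \eqref{tail} by $W'(T)$ and integrating over $T>0$, we obtain
\begin{equation}\label{tailW}
\int_0^\infty\bigl(2tW'(t)-W(t)\bigr)\,q_t(x,y)\,\frac{dt}{t^{3/2}}>0 .
\end{equation}
The integrals converge because $q_t$ is bounded and decays exponentially in $t$.

\section{Proof of the lower bound II: the Pohozaev kernel}\label{sec:kernel}

\subsection{The Pohozaev identity as a double integral}

\begin{lem}\label{lem:poho}
If $u$ solves \eqref{P} and $F=f(u)$, then for every $z\in\Omega$,
\[
\iint_{\Omega\times\Omega}Z_z(x,y)F(x)F(y)\,dx\,dy=0 .
\]
In particular, if $Z_z>0$ off the diagonal for some $z\in\Omega$, then \eqref{P} has no solution.
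\end{lem}

\begin{proof}
We have $F/u\in L^{3/2}$. In the Hartree case this holds because $|x|^{-\mu}*u^{6-\mu}\in L^{6/\mu}$ and $u^{4-\mu}\in L^{6/(4-\mu)}$. By the Brezis--Kato argument $u$ belongs to every $L^p$ with $p<\infty$. Hence so does $F$, and then $u$ and $F$ are bounded.

We have $4\pi u=\int G_a(\cdot,y)F(y)\,dy$. By Lemma~\ref{lem:basic}(iv) and the symmetry of $G_a$,
\[
\iint Z_z(x,y)F(x)F(y)\,dx\,dy=-4\pi\int_\Omega F\,\bigl(u+2(x-z)\cdot\nabla u\bigr)\,dx .
\]
The last integral is a multiple of the derivative at $\tau=1$ of $\cN\bigl(\tau^{1/2}u(z+\tau(\cdot-z))\bigr)$. The differentiation is justified because $u^6$ and $u^{6-\mu}$ are compactly supported functions in $H^1(\R^3)$. Since $\cN$ is invariant under this scaling, the integral vanishes.
\end{proof}

\subsection{Positivity of the kernel}
Differentiating \eqref{Gheat}, we obtain for $x\ne y$
\begin{equation}\label{Zheat}
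\sqrt{4\pi}\,Z_z(x,y)=\int_0^\infty e^{-r^2/4t}\Bigl[\Bigl(\frac{r^2}{2t}-1\Bigr)q_t(x,y)-\cD_zq_t(x,y)\Bigr]\frac{dt}{t^{3/2}} .
\end{equation}

\begin{Prop}\label{prop:positive}
Assume \eqref{newton}. Let $x,y,z\in\Omega$ with $x\neq y$, and suppose that
\begin{equation}\label{hot}
q_t(x,y)\le q_t(z,z)\qquad\text{for all }t>0 .
\end{equation}
Then $Z_z(x,y)>0$.
\end{Prop}

\begin{proof}
The function $\tau\mapsto\log q_t\bigl(z+\tau(x-z),z+\tau(y-z)\bigr)$ is concave, and by \eqref{hot} its value at $1$ does not exceed its value at $0$. So its derivative at $1$ is nonpositive, that is, $\cD_zq_t(x,y)\le0$. The remaining term of \eqref{Zheat} is the integral in \eqref{tailW} with $W(t)=e^{-r^2/4t}$, and is therefore positive.
\end{proof}

\subsection{Comparison with the Newton kernel}

\begin{proof}[Proof of Theorem~\ref{thm:green}]
Inequality \eqref{newton} says that $H_a\ge0$, so it implies $\phi_a\ge0$. We prove the converse.

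\emph{Step 1: if $H_a\ge0$, then $H_a>0$ off the diagonal.} Let $x\ne y$ and $c=\frac{x+y}2$. Log-concavity and symmetry give
\[
q_t(c,c)\ge\sqrt{q_t(x,y)\,q_t(y,x)}=q_t(x,y).
\]
Hence $Z_c(x,y)>0$ by Proposition~\ref{prop:positive}. For fixed $c\in\Omega$ and a unit vector $e$, this says that
\[
\frac d{dr}\Bigl[r\,G_a\bigl(c+\tfrac r2e,\,c-\tfrac r2e\bigr)\Bigr]=-Z_c\bigl(c+\tfrac r2e,\,c-\tfrac r2e\bigr)<0
\]
as long as both points lie in $\Omega$. The quantity in brackets tends to $1$ as $r\to0$, so it is less than $1$ for $r>0$.

\emph{Step 2: continuity in the potential.} Assume $\phi_a\ge0$. For $\gamma\ge0$ the potential $a+\gamma$ satisfies the standing hypotheses, and $H_{a+\gamma}\ge0$ once $a+\gamma\ge0$. Let $\gamma_0$ be the infimum of the $\gamma\ge0$ with $H_{a+\gamma}\ge0$. By Lemma~\ref{lem:basic}(iii), $H_{a+\gamma_0}\ge0$.

Suppose that $\gamma_0>0$. Then $H_{a+\gamma_0}$ is positive on the diagonal, because $\phi_{a+\gamma_0}>\phi_a\ge0$. It is positive off the diagonal by Step~1. By Lemma~\ref{lem:basic}(ii) it is continuous, and it is at least $1/(2D)$ near the boundary of $\Omega\times\Omega$. Hence $\inf H_{a+\gamma_0}>0$. By Lemma~\ref{lem:basic}(iii), $H_{a+\gamma}\ge0$ for $\gamma$ slightly smaller than $\gamma_0$, a contradiction. Thus $\gamma_0=0$.
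\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:range}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:exist} gives (i) $\Rightarrow$ (ii) $\Rightarrow$ (iii) $\Rightarrow$ (iv).

Let $\Gamma\subset O(3)$ be the symmetry group of $(\Omega,a)$, which is compact. We have $q_t(Rx,Ry)=q_t(x,y)$ for $R\in\Gamma$. The Haar average of $(Rx,Ry)$ is fixed by $\Gamma$, so it equals $(0,0)$. In particular $0\in\Omega$. Lemma~\ref{lem:contraction} and Jensen's inequality yield
\begin{equation}\label{center}
q_t(x,y)\le q_t(0,0)\qquad\text{for all }x,y\in\Omega,\ t>0 .
\end{equation}
By \eqref{Gheat}, it follows that $\phi_a\ge\phi_a(0)$ in $\Omega$.

Suppose that (i) fails. Then $\phi_a\ge0$ in $\Omega$, and Theorem~\ref{thm:green} gives \eqref{newton}. By \eqref{center} and Proposition~\ref{prop:positive}, $Z_0>0$ off the diagonal. By Lemma~\ref{lem:poho}, (iv) fails.
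\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:range}]
Testing the equation with the first eigenfunction excludes $\lambda\ge\lambda_1$. For $\lambda<\lambda_1$, Theorem~\ref{thm:main} shows that a solution exists exactly when $\phi_{-\lambda}(0)=\min\phi_{-\lambda}$ is negative, that is, when $\lambda>\lambda^*$. For a box centered at the origin, the method of images gives
\[
q_t(0,0)=e^{\lambda t}\prod_{i=1}^3\sum_{n\in\mathbb Z}(-1)^ne^{-n^2l_i^2/4t}.
\]
By \eqref{Gheat}, the equation $\phi_{-\lambda}(0)=0$ is then \eqref{box}.
\end{proof}

For the unit ball $B_1$ one has $\phi_{-\lambda}(0)=\sqrt\lambda\cot\sqrt\lambda$. So $\lambda^*(B_1)=\pi^2/4$, and we recover the theorem of Brezis and Nirenberg.

\section{Proofs of Theorems~\ref{thm:convex} and \ref{thm:star}}\label{sec:rest}

In this section $a\equiv-\lambda$. We write $q_t=e^{\lambda t}P_t$, where $P_t(x,y)$ is the probability that the bridge in \eqref{FK} stays in $\Omega$.

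\subsection{Arbitrary convex domains}

\begin{proof}[Proof of Theorem~\ref{thm:convex}\textup{(a)}]
After a translation, $0\in\Omega$ and $-\Omega\subset\fm\Omega$. With $\theta=2/(1+\fm)$ we then have $\frac\theta2(\Omega-\Omega)\subset\Omega$. Fix $x\ne y$ in $\Omega$. By Lemma~\ref{lem:poho} it suffices to show that $Z_0(x,y)>0$.

\emph{Step 1: a substitute for \eqref{center}.} Let $\mathbb P$ be the law of $\sqrt2\,b$ on the space of continuous paths $\omega:[0,1]\to\R^3$ vanishing at both ends. This Gaussian measure is even and log-concave \cite{Bo1}. The set
\[
\mathcal C(x,y):=\{\omega:\ (1-s)x+sy+\omega_s\in\Omega\text{ for all }s\in[0,1]\}
\]
is open and convex, and $P_t(x,y)=\mathbb P\bigl(t^{-1/2}\mathcal C(x,y)\bigr)$.

Write $\mathcal C=\mathcal C(x,y)$ and let $0<\tau\le1$. Paths in $\frac\theta2(\mathcal C-\mathcal C)$ take values in $\Omega$. By the convexity of $\Omega$,
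\[
\mathcal C(\tau x,\tau y)\supset\tau\mathcal C+(1-\tau)\tfrac\theta2(\mathcal C-\mathcal C).
\]
The right-hand side is a convex combination of $\sigma\mathcal C$ and $-\sigma\mathcal C$, where $\sigma=\tau+(1-\tau)\theta$. Hence $P_t(\tau x,\tau y)\ge P_{t/\sigma^2}(x,y)$, with equality at $\tau=1$. Differentiating at $\tau=1$ gives
\[
\cD_0P_t\le-2(1-\theta)\,t\,\partial_tP_t .
\]
We insert this in \eqref{Zheat} and integrate by parts in $t$. Since $2(1-\theta)=\theta(\fm-1)$, the result is
\begin{equation}\label{Zasym}
\sqrt{4\pi}\,Z_0(x,y)\ge\theta\int_0^\infty e^{\lambda t-r^2/4t}\Bigl(\frac{r^2}{2t}-1-2\kappa t\Bigr)P_t(x,y)\,\frac{dt}{t^{3/2}},\qquad \kappa:=\frac{\fm-1}2\max\{\lambda,0\}.
\end{equation}

\emph{Step 2: the choice of $W$.} Let $\beta=\lambda^*-\lambda$. The assumption on $\lambda$ gives $\beta\ge4\kappa$. Put
\[
\psi(t)=e^{-\beta t-r^2/4t},\qquad W(t)=\psi(t)+(\beta-\kappa)\sqrt t\int_0^t\frac{\psi(s)}{\sqrt s}\,ds .
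\]
A computation shows that $2tW'-W=\bigl(\frac{r^2}{2t}-1-2\kappa t\bigr)\psi$. So the integral in \eqref{Zasym} is the one in \eqref{tailW} for the potential $-\lambda^*$. This potential satisfies \eqref{newton} by Theorem~\ref{thm:green}, and it remains to check that $W'\ge0$. We have
\[
2tW'(t)=\Bigl(\frac{r^2}{2t}-2\kappa t\Bigr)\psi(t)+(\beta-\kappa)\sqrt t\int_0^t\frac{\psi(s)}{\sqrt s}\,ds .
\]
If $r^2\ge4\kappa t^2$, both terms are nonnegative. Otherwise, for $t/4\le s\le t$,
\[
\log\frac{\psi(s)}{\psi(t)}=(t-s)\Bigl(\beta-\frac{r^2}{4ts}\Bigr)\ge(t-s)(\beta-4\kappa)\ge0 .
\]
The second term is then at least $3\kappa t\psi(t)$, while the first is at least $-2\kappa t\psi(t)$.
\end{proof}

\subsection{Nearly symmetric convex domains}

\begin{proof}[Proof of Theorem~\ref{thm:convex}\textup{(b)}]
Existence for $\lambda^*<\lambda<\lambda_1$ follows from Proposition~\ref{prop:exist}, and $\lambda\geq\lambda_1$ is excluded as before. Suppose that there are convex domains $\Omega_j\to\Omega_0$ in which \eqref{P} is solvable for some $\lambda_j\le\lambda^*(\Omega_j)$. We have $(1-\varepsilon_j)\Omega_0\subset\Omega_j\subset(1+\varepsilon_j)\Omega_0$ with $\varepsilon_j\to0$, so $\lambda^*(\Omega_j)\to\lambda^*(\Omega_0)$. By part (a) we may assume that $\lambda_j\to\lambda\in(0,\lambda^*(\Omega_0)]$.

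Quantities related to $(\Omega_j,\lambda_j)$ carry the index $j$, and those related to $(\Omega_0,\lambda)$ carry none. Let
\[
\Phi_j(x,y):=\frac{\cos(\sqrt{\lambda_j}\,r)}r-G_j(x,y).
\]
This function is symmetric, solves the Helmholtz equation in each variable, and equals $\phi_j$ on the diagonal. By domain monotonicity, scaling and Lemma~\ref{lem:basic}, $\Phi_j\to\Phi$ locally uniformly in $\Omega_0\times\Omega_0$. By elliptic regularity the convergence holds in $C^\infty_{\rm loc}$.

\emph{Step 1: the center of dilation.} By \eqref{Gheat},
\[
\phi(x)-\phi(0)=4\pi\int_0^\infty\bigl(p_t(0,0)-p_t(x,x)\bigr)\,dt .
\]
By \eqref{center} and log-concavity, the integrand is nonnegative and nondecreasing along rays from $0$. As $t\to\infty$, $e^{(\lambda_1-\lambda)t}p_t(x,x)\to e_1(x)^2$ in $C^2_{\rm loc}$, where $e_1>0$ is the normalized first eigenfunction. Moreover $\nabla^2\log e_1\le-\pi^2/D^2$, by \cite{AC} and approximation by smooth strictly convex domains. So for large $t$ the integrand has a nondegenerate minimum at $0$. It follows that $\nabla^2\phi(0)>0$ and, since $\phi(0)\geq0$,
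\begin{equation}\label{diag}
\phi(x)+x\cdot\nabla\phi(x)>0\qquad\text{for }x\ne0 .
\end{equation}
For large $j$, therefore, $\phi_j$ is convex in a fixed ball about $0$ and has a critical point $z_j\to0$. Let $Z^j$ be the Pohozaev kernel of $(\Omega_j,\lambda_j)$ with center $z_j$, and let $Z$ be that of $(\Omega_0,\lambda)$ with center $0$. Then
\begin{equation}\label{Zj}
Z^j=\Psi_j+\sqrt{\lambda_j}\,\sin(\sqrt{\lambda_j}\,r),\qquad\Psi_j:=(1+\cD_{z_j})\Phi_j,
\end{equation}
and $Z^j\to Z$ locally uniformly, including on the diagonal. We show that $Z^j>0$ off the diagonal for large $j$, which contradicts Lemma~\ref{lem:poho}.

\emph{Step 2: near $(0,0)$.} Let $c=\frac{x+y}2$. The function $\Psi_j$ is symmetric and has uniformly bounded second derivatives near $(0,0)$. Therefore
\[
\Psi_j(x,y)\ge\Psi_j(c,c)-Cr^2=\phi_j(c)+(c-z_j)\cdot\nabla\phi_j(c)-Cr^2\ge-Cr^2 ,
\]
where we used that $\phi_j$ is nonnegative and locally convex. By \eqref{Zj}, $Z^j(x,y)>0$ for $x\ne y$ in a fixed neighborhood of $0$.

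\emph{Step 3: near the boundary.} Let $\delta=\operatorname{dist}(x,\partial\Omega_j)$. We claim that there is $\delta_0>0$, independent of large $j$, such that
\[
P^j_t(x,y)\le P^j_t(z_j,z_j)\qquad\text{for all }t>0,\ y\in\Omega_j,\quad\text{whenever }\delta\le\delta_0 .
\]
Comparison with a supporting half-space gives $P^j_t(x,y)\le1-e^{-C\delta/t}$. Comparison with a ball about $z_j$ gives $P^j_t(z_j,z_j)\ge1-e^{-c_0/t}$ for $t\le1$, with some $c_0>0$. This settles the case $t\le1$.

For $t\ge1$ put $E_j=\lambda_1(\Omega_j)-\lambda_j$. The eigenfunction expansion and the half-space bound give
\[
p^j_t(x,y)\le e^{-E_j(t-1)}\sqrt{p^j_1(x,x)\,p^j_1(y,y)}\le C\sqrt\delta\,e^{-E_jt},\qquad p^j_t(z_j,z_j)\ge e_{1,j}(z_j)^2e^{-E_jt}.
\]
Since $e_{1,j}(z_j)\to e_1(0)>0$ and $g_t(0)\le Cg_t(x-y)$, the claim follows.

By Theorem~\ref{thm:green} and Proposition~\ref{prop:positive}, $Z^j(x,y)>0$ whenever $x\ne y$ and one of the two points is within $\delta_0$ of $\partial\Omega_j$.

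\emph{Step 4: conclusion.} For large $j$, the remaining pairs lie in a fixed compact subset of $(\Omega_0\times\Omega_0)\setminus\{(0,0)\}$. There the continuous function $Z$ is positive, by Proposition~\ref{prop:positive} off the diagonal and by \eqref{diag} on it. So $Z^j>0$ on this set for large $j$.
\end{proof}

\subsection{Star-shaped domains}\label{sec:star}

\begin{proof}[Proof of Theorem~\ref{thm:star}]
Let $\theta$ now denote the latitude on the unit sphere. Consider the cone $K=\{x\ne0:|\theta|<\pi/6\}$ and its truncation $K_1=K\cap B_1$. All functions in this proof are invariant under rotations about the polar axis. Away from the axis they depend on two variables only, so there the embedding of $H^1$ into $L^6_{\rm loc}$ is compact. Let $\cS$ be the Sobolev constant, and put $Q(u)=\int(|\nabla u|^2-\lambda u^2)$ and
\[
\Sigma:=\inf\Bigl\{\int|\nabla u|^2:u\in\dot H^1_0(K),\ \|u\|_6=1\Bigr\},\qquad
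m:=\inf\{Q(u):u\in H^1_0(K_1),\ \|u\|_6=1\}>0 .
\]

\emph{Step 1: the truncated cone.} The substitution $u=|x|^{-1/2}w(t,\theta)$, $t=\log|x|$, turns $\Sigma$ into a subcritical, translation invariant problem on the strip $\R\times(-\frac\pi6,\frac\pi6)$. Its quadratic form is $\int(w_t^2+w_\theta^2+\frac14w^2)\cos\theta$. By concentration-compactness it has a minimizer $w\ge0$, and $w\to0$ uniformly as $|t|\to\infty$.

The first transversal eigenvalue is at least $9\cos\frac\pi6>7$. Hence $Y(t)=(\int w^2\cos\theta\,d\theta)^{1/2}$ satisfies $Y''\ge4Y$ for large $|t|$, and so $|w|+|\nabla w|\le Ce^{-2|t|}$. Cutting off the minimizer at $|x|=R$ and rescaling it into $K_1$, we obtain, for some $c_1>0$ and large $R$,
\[
m\le\Sigma+CR^{-4}-c_1\lambda R^{-2}<\Sigma .
\]
The splitting argument of Proposition~\ref{prop:exist}, with $\Sigma$ in place of $\cS$, shows that the set $\mathcal M$ of minimizers for $m$ is nonempty and compact in $L^6$. Fix $\eta\in(0,1)$ with $m\eta^{2/3}<\cS$. Then fix $\delta>0$ such that $\int_{B_\delta}u^6<\eta$ for all $u\in\mathcal M$.

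\emph{Step 2: the approximating domains.} Let $\Omega_j=\{|x|<R_j(\theta)\}$. Here the $R_j$ are smooth even functions with values in $(0,1]$, constant near the poles, which decrease to the indicator function of $[-\frac\pi6,\frac\pi6]$. These domains are smooth, centrally symmetric and strictly star-shaped. They lie in $B_1$, so $\lambda^*(\Omega_j)\ge\pi^2/4$. For large $j$, the sets $\overline\Omega_j\setminus B_\delta$ stay at a fixed distance from the axis. Define
\[
m_j:=\inf\Bigl\{Q(u):u\in H^1_0(\Omega_j),\ \|u\|_6=1,\ \int_{B_\delta}u^6\le\eta\Bigr\}\le m .
\]

Let $u$ be a weak limit of a minimizing sequence, and put $\nu=1-\|u\|_6^6$. Mass can be lost only in $B_\delta$. So $\nu\le\eta$ and $\int_{B_\delta}u^6\le\eta-\nu\le\eta(1-\nu)$, which shows that $u/\|u\|_6$ is admissible. The Brezis--Lieb lemma gives
\begin{equation}\label{split}
m_j\ge m_j(1-\nu)^{1/3}+\cS\nu^{1/3}.
\end{equation}
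Hence $\cS\nu^{1/3}\le m\nu$, and $\nu=0$ by the choice of $\eta$. Thus $m_j$ is attained by some $u_j\ge0$.

\emph{Step 3: the constraint is inactive.} Along a subsequence, $u_j$ converges weakly to a function $u$ that vanishes outside $\overline{K_1}$. Since $K_1$ is Lipschitz away from the origin, which has zero capacity, $u\in H^1_0(K_1)$. As in Step~2, \eqref{split} holds with $m$ in place of $m_j$, and again $\nu=0$. So $u_j\to u$ in $L^6$ and $u\in\mathcal M$. Consequently $\int_{B_\delta}u_j^6<\eta$ for large $j$ in the subsequence. By the principle of symmetric criticality and the strong maximum principle, a multiple of $u_j$ solves \eqref{BN} in $\Omega_j$.
\end{proof}

\appendix
\section{Basic computations}

\begin{lem}\label{lem:basic}
Let $\Omega$ be bounded and convex, let $a\in C(\overline\Omega)$, and let $L$ be coercive.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $0<G_a\le C/r$ and
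\begin{equation}\label{Gheat}
G_a(x,y)=\frac1{\sqrt{4\pi}}\int_0^\infty e^{-r^2/4t}q_t(x,y)\,\frac{dt}{t^{3/2}},\qquad
\phi_a(x)=\frac1{\sqrt{4\pi}}\int_0^\infty\bigl(1-q_t(x,x)\bigr)\frac{dt}{t^{3/2}} .
\end{equation}
Off the diagonal, the first integral may be differentiated in $x$ and $y$.
\item $H_0$ is continuous on $\Omega\times\Omega$, and $H_0\ge1/D$. The difference $H_a-H_0$ extends continuously to $\overline\Omega\times\overline\Omega$ and vanishes on the boundary of this set.
\item $H_{a+\gamma}(x,y)$ is strictly increasing in $\gamma\geq0$, and $\|H_{a+\gamma}-H_{a+\gamma'}\|_\infty\le C|\gamma-\gamma'|$.
\item $\sup_{y\in\Omega}\|\nabla G_a(\cdot,y)\|_{L^1(\Omega)}<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $G_a=4\pi\int_0^\infty p_t\,dt$ and $1/r=4\pi\int_0^\infty g_t(x-y)\,dt$. By \eqref{FK} and coercivity, $q_t$ is bounded and decays exponentially in $t$. Also $q_t=1+O(t)$ as $t\to0$, locally uniformly in $\Omega\times\Omega$. Together with interior gradient estimates for $p_t$, this gives (i).

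The function $H_0(\cdot,y)$ is harmonic with boundary values $1/r\ge1/D$. For two coercive potentials $a$ and $\tilde a$, the resolvent identity reads
\[
H_{\tilde a}(x,y)-H_a(x,y)=\frac1{4\pi}\int_\Omega G_a(x,w)\,(\tilde a-a)(w)\,G_{\tilde a}(w,y)\,dw .
\]
By (i), and since every boundary point is regular, the map $x\mapsto G_a(x,\cdot)$ is continuous from $\overline\Omega$ to $L^2(\Omega)$ and vanishes on $\partial\Omega$. This proves (ii) and (iii).

Statement (iv) is classical for $a=0$; see \cite[Theorem~1.1]{GW}. In general, $-\Delta(G_a-G_0)(\cdot,y)=-aG_a(\cdot,y)$ is bounded in $L^2$ uniformly in $y$, so $(G_a-G_0)(\cdot,y)$ is bounded in $H^1_0(\Omega)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} B. Andrews and J. Clutterbuck, \emph{Proof of the fundamental gap conjecture}, J. Amer. Math. Soc. 24 (2011), 899--916.

\bibitem{BC} A. Bahri and J.-M. Coron, \emph{On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain}, Comm. Pure Appl. Math. 41 (1988), 253--294.

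\bibitem{BFL} R. D. Benguria, R. L. Frank and M. Loss, \emph{The sharp constant in the Hardy--Sobolev--Maz'ya inequality in the three dimensional upper half-space}, Math. Res. Lett. 15 (2008), 613--622.

\bibitem{Bo1} C. Borell, \emph{Convex measures on locally convex spaces}, Ark. Mat. 12 (1974), 239--252.

\bibitem{Bo2} C. Borell, \emph{Greenian potentials and concavity}, Math. Ann. 272 (1985), 155--160.

\bibitem{BL} H. J. Brascamp and E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976), 366--389.

\bibitem{B} H. Brezis, \emph{Elliptic equations with limiting Sobolev exponents: the impact of topology}, Comm. Pure Appl. Math. 39 (1986), S17--S39.

\bibitem{BN} H. Brezis and L. Nirenberg, \emph{Positive solutions of nonlinear elliptic equations involving critical Sobolev exponents}, Comm. Pure Appl. Math. 36 (1983), 437--477.

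\bibitem{BH} C. J. Budd and A. R. Humphries, \emph{Numerical and analytical estimates of existence regions for semi-linear elliptic equations with critical Sobolev exponents in cuboid and cylindrical domains}, J. Comput. Appl. Math. 151 (2003), 59--84.

\bibitem{DK} N. De Nitti and T. K\"onig, \emph{Critical functions and blow-up asymptotics for the fractional Brezis--Nirenberg problem in low dimension}, Calc. Var. Partial Differential Equations 62 (2023).

\bibitem{D} O. Druet, \emph{Elliptic equations with critical Sobolev exponents in dimension 3}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 19 (2002), 125--142.

\bibitem{DL} O. Druet and P. Laurain, \emph{Stability of the Poho\v zaev obstruction in dimension 3}, J. Eur. Math. Soc. 12 (2010), 1117--1149.

\bibitem{FKK} R. L. Frank, T. K\"onig and H. Kova\v r\'{\i}k, \emph{Energy asymptotics in the three-dimensional Brezis--Nirenberg problem}, Calc. Var. Partial Differential Equations 60 (2021).

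\bibitem{GY} F. Gao and M. Yang, \emph{The Brezis--Nirenberg type critical problem for the nonlinear Choquard equation}, Sci. China Math. 61 (2018), 1219--1242.

\bibitem{GT} M. Grossi and F. Takahashi, \emph{Nonexistence of multi-bubble solutions to some elliptic equations on convex domains}, J. Funct. Anal. 259 (2010), 904--917.

\bibitem{G} B. Gr\"unbaum, \emph{Measures of symmetry for convex sets}, Proc. Sympos. Pure Math. 7, Amer. Math. Soc., 1963, 233--270.

\bibitem{GW} M. Gr\"uter and K.-O. Widman, \emph{The Green function for uniformly elliptic equations}, Manuscripta Math. 37 (1982), 303--342.

\bibitem{KL} T. K\"onig and P. Laurain, \emph{Multibubble blow-up analysis for the Brezis--Nirenberg problem in three dimensions}, arXiv:2208.12337.

\bibitem{LW} X. Liang and W. Wang, \emph{Convexity of inverse spectral Green kernels and nondegeneracy of Robin centers in convex domains}, arXiv:2609.29288.

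\bibitem{L} E. H. Lieb, \emph{Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities}, Ann. of Math. 118 (1983), 349--374.

\bibitem{VWY} G. Vaira, Y. Wu and M. Yang, \emph{Critical functions and asymptotics for fractional Hartree Brezis--Nirenberg problems in low dimensions}, arXiv:2610.26161.

\end{thebibliography}

\end{document}
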